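\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\calO}{\mathcal O}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Lef}{\operatorname{Lef}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title[Homological stability for Lefschetz pencils]{Homological stability for Lefschetz pencils and other multi-jet conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
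Let $X$ be a smooth complex projective variety and consider the space of Lefschetz pencils of hypersurfaces of degree $d$ in $X$. We prove that each Betti number of this space is eventually constant in $d$, that its homology modulo a prime $p$ is eventually periodic with period a power of $p$, and that the invariant factors of its integral homology are eventually quasi-polynomial.

The same holds for the complement of every discriminant defined by a thin condition on the jets of a section at several points. In a range of degrees growing linearly with $d$, the homology of such a complement is computed by matrices whose entries are integer-valued polynomials in $d$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $X$ be a connected smooth complex projective variety of dimension $n\geq1$ and let $A$ be an ample line bundle on $X$. A pencil of divisors in $|A^d|$ is a \emph{Lefschetz pencil} if two of its members meet transversally and every member is either smooth or has a single singular point, which is a node. These pencils form an open subset of a Grassmannian,
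\[
\Lef_d(X)\subset \operatorname{Gr}\bigl(2,H^0(X,A^d)\bigr).
\]
We ask whether the homology of this space stabilizes as $d$ grows.

This is a case of the stabilization problem for complements of discriminants. That problem goes back to Arnold, who treated polynomials without multiple roots \cite{Ar} and asked for analogues for the discriminants and bifurcation sets of singularities \cite{AP}. The local theory was developed by Vassiliev \cite{Va}. For linear systems on a projective variety, Vakil and Wood \cite{VW} predicted that the rational homology of the space of smooth divisors stabilizes. This was proved by Tommasi for $\BP^n$ \cite{To} and by Aumonier for all $X$ \cite{Au}; see also Das and Howe \cite{DH}. Aumonier deduces it from an $h$-principle, which compares algebraic sections with continuous sections of a jet bundle. Marked points were added by Aumonier and Das \cite{AD}.

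These results on linear systems concern conditions that can be tested at one point of $X$ at a time. The Lefschetz condition is not of this kind, because it requires any two critical points, however far apart, to have different critical values. This requirement removes a hypersurface from the space of pencils, so it already changes $H_1$. As far as we know, the stabilization problem has remained open for $\Lef_d(X)$, and more generally for conditions on multi-jets.

In this paper we solve it for all \emph{thin multi-jet conditions} on the sections of a vector bundle $E\otimes A^d$ (Definition \ref{D:thin}). Thinness is a dimension count, saying that the forbidden configurations do not occur generically, even when some of their points and jets are prescribed. Let $\Omega_d$ be the space of sections with no forbidden configuration. Our main result (Theorem \ref{T:main}) provides, for each $h$, a single finite complex of free modules over the ring of integer-valued polynomials whose value at $d$ computes the homology of $\Omega_d$ in degrees at most $h$. This holds as soon as $d$ exceeds a linear function of $h$. For Lefschetz pencils and $A$ very ample the bound is $d\geq12h+17$. It follows (Corollaries \ref{C:stability} and \ref{C:Lef}) that for each $i$ and all large $d$
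\begin{equation}\label{E:intro}
H_i(\Lef_d(X);\BZ)\cong\BZ^{b}\oplus\BZ/q_1(d)\oplus\cdots\oplus\BZ/q_l(d),
\end{equation}
where $b$ and $l$ do not depend on $d$ and each $q_j$ is the product of a polynomial and a periodic function. Moreover $H_i(\Lef_d(X);\BZ/p)$ is periodic throughout the linear range, with period a power of $p$. The torsion in \eqref{E:intro} does vary with $d$, already for $i=1$ and $X=\BP^2$. The periodicity is analogous to the one found for configuration spaces of closed manifolds by Nagpal \cite{Na} and by Cantero and Palmer \cite{CP}.

The proof combines Lefschetz duality with a Mayer--Vietoris cube. We first resolve the discriminant by a space that records at most $R$ points of $X$, where $R$ depends only on $h$. The resolution is a finite union of closed pieces, on each of which the recorded points stay in a few small balls. Duality turns this union into a cubical diagram of chain complexes. The bundle $A$ is trivial on the balls, so the vertices of the cube do not depend on $d$. Only the gluing does, through the $d$-th powers of the transition functions of $A$. After dividing by a high power of an augmentation ideal, a $d$-th power can be expanded by the binomial formula, and this produces the polynomials.

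Several ingredients come from earlier work. The resolution is a variant of Vassiliev's \cite{Va}. Describing the complement of a union of subpolyhedra by a cube of complexes is the method of Lambrechts and Stanley \cite[\S9]{LS}. Covers in which every set of $R$ points lies in a single member come from the manifold calculus of Weiss \cite{We}. Deducing rational stability from a model that depends polynomially on the line bundle is an idea used in \cite{AD}, and integer-valued polynomials were used for integral models by Ekedahl \cite{Ek}. In contrast with \cite{Au} and \cite{AD}, we do not need a section space approximating $\Omega_d$, nor an explicit rational model.

The paper is organized as follows. Section \ref{S:notation} fixes notation and Section \ref{S:conditions} introduces thin multi-jet conditions. In Section \ref{S:resolution} we resolve the discriminant, and in Section \ref{S:cube} we dualize the resolution and decompose it into a cube. Section \ref{S:twist} contains the algebraic result on twisting by powers of a torsor. The main theorem is proved in Section \ref{S:main}. In the last section we apply it to Lefschetz pencils and to generic coverings of the plane, and we say what it leaves open.

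\section{Notation}\label{S:notation}

Chain complexes are graded homologically and $C(-)$ denotes integral singular chains. A chain map is \emph{$c$-connected} if its mapping cone has no homology in degrees at most $c$. Between complexes of free abelian groups, such a map induces isomorphisms in degrees less than $c$ with any coefficients. We write $\Conf_r(X)$ for the variety of $r$-element subsets of $X$. Dimensions of constructible sets are complex dimensions.

For a locally compact space, $H^*_c$ is sheaf cohomology with compact supports. Besides the long exact sequence of a closed subset, we use two standard facts. A map $f$ has a Leray spectral sequence $H^p_c(R^jf_!\BZ)\Rightarrow H_c^{p+j}$, and the stalks of $R^jf_!\BZ$ are the groups $H^j_c$ of the fibres. If a sheaf on a variety has zero stalks outside a constructible set of dimension $\delta$, then its groups $H_c^p$ vanish for $p>2\delta$.

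For closed semialgebraic subsets $D\subset D'$ of an open semialgebraic set $N\subset\BR^e$, Lefschetz duality \cite[VIII.7]{Do} gives
\begin{equation}\label{E:duality}
H_i(N\smallsetminus D,\,N\smallsetminus D')\cong H_c^{e-i}(D'\smallsetminus D).
\end{equation}
When $N$ is replaced by a smaller open set, the inclusion on the left corresponds to extension by zero on the right.

Let $J\mapsto C_J$ be a covariant functor from the non-empty subsets of $\{1,\dots,l\}$ to chain complexes. Its \emph{total complex} $\Tot_JC_J$ is the sum of the $C_J$, each shifted down by $|J|-1$, with the internal and the \v Cech differentials. The next lemma is the chain-level counterpart of \cite[Proposition 9.1 and Theorem 9.2]{LS}.

\begin{lemma}\label{L:MV}
Let $D_1,\dots,D_l$ be closed subsets of a space $Z$ and set $D_J=\bigcap_{j\in J}D_j$. Then $C(Z\smallsetminus\bigcup_jD_j)\to\Tot_JC(Z\smallsetminus D_J)$ is a quasi-isomorphism.
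\end{lemma}
\begin{proof}
The case $l=1$ is trivial and the case $l=2$ is the Mayer--Vietoris theorem. In general set $D'=D_1\cup\dots\cup D_{l-1}$. By induction, the terms with $l\notin J$ compute $C(Z\smallsetminus D')$, and those with $J\supsetneq\{l\}$ compute $C(Z\smallsetminus(D'\cap D_l))$ up to a shift. This reduces the claim to the two sets $D'$ and $D_l$.
\end{proof}

Finally, $\Lambda\subset\BQ[t]$ is the ring of polynomials taking integer values on $\BZ$. It is a free abelian group with basis the $\binom tj$. For a complex $M$ of free $\Lambda$-modules and $d\in\BZ$, we write $M(d)$ for the complex of abelian groups obtained by base change along evaluation at $t=d$.

\section{Thin multi-jet conditions}\label{S:conditions}

Fix an algebraic vector bundle $E$ on $X$ and integers $k\geq0$ and $a\geq1$. Let $\mathcal J$ be the total space of the bundle of $k$-jets of sections of $E$. For an open set $U\subset X$ in the classical topology, $\calO(U,E)$ denotes the Fr\'echet space of holomorphic sections.

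A \emph{multi-jet condition} consists of constructible subsets $\Sigma_r\subset\mathcal J^r$, for $1\leq r\leq a$, lying over tuples of distinct points. We require $\Sigma_r$ to be invariant under permutations, and under multiplication of any one of the $r$ jets by the jet of an invertible function.

Let $L$ be a line bundle and let $s$ be a holomorphic section of $E\otimes L$ over an open set. A \emph{bad set} of $s$ is a set of $r$ points, $1\leq r\leq a$, at which the jets of $s$ form an element of $\Sigma_r$. Here we trivialize $L$ near these points, and the choice of trivialization does not matter. The section is \emph{good on} a subset if that subset contains no bad set. We write $B(s)$ for the union of all the bad sets of $s$.

\begin{defin}\label{D:thin}
A multi-jet condition is \emph{thin} if it has the following two properties.
\begin{itemize}
\item[(i)] For every open $U\subset X$, the set of $(s,x_1,\dots,x_a)\in\calO(U,E)\times U^a$ such that $s$ is good on $\{x_1,\dots,x_a\}$ is open. The $x_i$ need not be distinct.
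\item[(ii)] For $0\leq r'<r\leq a$, every fibre of the projection $\Sigma_r\to\mathcal J^{r'}$ has codimension greater than $n(r-r')$ in $\mathcal J^{r-r'}$.
\end{itemize}
\end{defin}

For $a=1$ this says that $\Sigma_1$ is closed of codimension at least $n+1$, the codimension hypothesis of \cite{Au}. From now on we fix a thin condition, and we set
\[
V=H^0(X,E\otimes L),\qquad v=\dim V,\qquad\Omega(L)=\{s\in V:s\text{ is good on }X\}.
\]
The set $\Omega(L)$ is constructible. It is open by (i) and the compactness of $X$, hence Zariski open.

We say that $L$ is \emph{$m$-spanning} if $V$ surjects onto the product of the spaces of $k$-jets at any $m$ or fewer distinct points. Suppose that $A$ is very ample and that $E\otimes A^{d_0}$ is globally generated. Then
\begin{equation}\label{E:spanning}
A^d\text{ is $m$-spanning for }d\geq d_0+m(k+1)-1.
\end{equation}
Indeed $E\otimes A^{d_0+k}$ generates $k$-jets at any one point, and we may multiply by $(k+1)$-st powers of linear forms that vanish at the other points but not at that one. If $A$ is only ample, apply this to a very ample power $A^e$ and to the bundles $E\otimes A^j$ for $0\leq j<e$. This again gives a bound linear in $m$.

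A \emph{chain} of bad sets is a sequence of bad sets of a section, none of which is contained in the union of its predecessors. Let
\[
\calZ_{r,j}\subset\Conf_r(X)\times V
\]
be the constructible set of pairs $(S,s)$ such that $S$ is the union of a chain of at least $j$ bad sets of $s$. The empty chain is allowed, so that $\calZ_{0,0}=V$.

\begin{lemma}\label{L:dimension}
If $L$ is $r$-spanning then $\dim\calZ_{r,j}\leq v-j$.
\end{lemma}
\begin{proof}
Order the points of $S$, and fix one of the finitely many combinatorial types of chain. Impose the conditions of the chain one after the other. By Definition \ref{D:thin}(ii), a bad set with $\nu\geq1$ new points imposes at least $n\nu+1$ conditions on those points and their jets, whatever the earlier jets are. The resulting subset of $\mathcal J^r$ thus has codimension at least $nr+j$. Over tuples of distinct points the evaluation map from $X^r\times V$ to the jets is a surjection of vector bundles, so taking preimages preserves codimension.
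\end{proof}

\section{A resolution of the discriminant}\label{S:resolution}

Fix an integer $h\geq0$ and set
\[
R=a(h+1),\qquad m=a(2h+3).
\]
We regard $X$ as a real algebraic submanifold of a Euclidean space.

For a compact semialgebraic set $K\subset X$, let $Y(K)$ be the set of functions $u\colon X\to[0,1]$ whose support is a subset of $K$ with at most $R$ elements. We give $Y(X)$ the quotient topology for the surjection
\begin{equation}\label{E:quotient}
(X\times[0,1])^R\to Y(X),\qquad (x_i,t_i)_i\mapsto\max_i\,t_i\mathbf 1_{x_i}.
\end{equation}
The region under the graph of this function is a compact subset of $X\times[0,1]$ that depends continuously on $(x_i,t_i)_i$ in the Hausdorff metric. Hence the equivalence relation defined by \eqref{E:quotient} is closed, and it is clearly semialgebraic. By a theorem of Brumfiel \cite{Br}, the quotient of a compact semialgebraic set by such a relation is a compact semialgebraic set, with a semialgebraic quotient map. We fix a semialgebraic embedding $Y(X)\subset\BR^e$.

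Scaling $u$ shows that $Y(X)$ is contractible. The functions with at most $r$ points in their support form a closed subset $Y_r(K)\subset Y(K)$. The difference $Y_r^\circ(K)=Y_r(K)\smallsetminus Y_{r-1}(K)$ is the space of pairs $(S,u)$ with $S\subset K$, $|S|=r$ and $u\in(0,1]^S$.

Consider
\[
O=\{(u,s)\in Y(X)\times V: s\text{ is good on }u^{-1}(1)\}.
\]
The complement of $O$ is closed. Indeed its preimage under \eqref{E:quotient} is the union, over the subsets $I\subset\{1,\dots,R\}$, of the loci where $t_i=1$ for $i\in I$ and $s$ is not good on $\{x_i\}_{i\in I}$. These loci are closed by Definition \ref{D:thin}(i).

The part of $O$ over $Y_r^\circ(X)$ maps to $\Conf_r(X)\times V$, with fibres
\[
\Phi(S,s)=\{u\in(0,1]^S:s\text{ is good on }u^{-1}(1)\}.
\]

\begin{lemma}\label{L:fibre}
If $|S|=r$ and $H^j_c(\Phi(S,s))\neq0$ then $(S,s)\in\calZ_{r,j}$.
\end{lemma}
\begin{proof}
We use the standard resolution of the complement of an arrangement by its intersection poset (compare \cite{ZZ}). The case $S=\emptyset$ is clear. Otherwise let $\mathcal P$ be the poset of non-empty subsets of $S$ that are unions of bad sets. For $T\in\mathcal P$ let $F_T\subset(0,1]^S$ be the closed face on which $u|_T=1$. Then $\Phi=\Phi(S,s)$ is the complement of the union of these faces, and the sequence of sheaves
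\[
0\to\BZ_\Phi\to\BZ\to\bigoplus_{T_1}\BZ_{F_{T_1}}\to\bigoplus_{T_1\subsetneq T_2}\BZ_{F_{T_2}}\to\cdots
\]
is exact. To see this at a point $u\notin\Phi$, note that the poset of those $T$ with $u\in F_T$ has a greatest element, so its order complex is acyclic.

Since $H_c^*((0,1])=0$, the space $(0,1]^S$ and the faces $F_T\cong(0,1]^{S\smallsetminus T}$ with $T\neq S$ have no compactly supported cohomology, while $F_S$ is a point. Therefore $H^j_c(\Phi)$ is a subquotient of the free abelian group on the sequences $T_1\subsetneq\dots\subsetneq T_j=S$ in $\mathcal P$. Given such a sequence, we obtain a chain of at least $j$ bad sets with union $S$ by adding bad sets one at a time.
\end{proof}

\begin{prop}\label{P:resolution}
Suppose that $L$ is $m$-spanning, and let $Q=O\smallsetminus(Y(X)\times\Omega(L))$. Then $H^i_c(Q)=0$ for $i>2v-h-2$.
\end{prop}
\begin{proof}
Let $\Delta\subset V\smallsetminus\Omega(L)$ be the Zariski closure of the set of $s$ with $|B(s)|>R$. A union of $h+1$ bad sets has at most $R$ points. Hence such an $s$ has a chain of $h+2$ bad sets, and this chain involves at most $a(h+2)\leq m$ points. By Lemma \ref{L:dimension},
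\begin{equation}\label{E:Delta}
\dim\Delta\leq v-h-2.
\end{equation}

We first show that the fibre $O_s$ has no compactly supported cohomology when $s\notin\Omega(L)\cup\Delta$. In that case $B(s)$ is non-empty and has at most $R$ elements. The functions in $O_s$ that are supported in $B(s)$ form a closed subset $O_s'$. It is obtained from the cube $[0,1]^{B(s)}$ by removing a non-empty union of closed faces through the vertex $(1,\dots,1)$. The cube and this union are both contractible, so $H^*_c(O_s')=0$. The support $S$ of a function in $O_s\smallsetminus O_s'$ is not a union of bad sets, so $H_c^*(\Phi(S,s))=0$ by Lemma \ref{L:fibre}. Filtering by $|S|$ and using the Leray spectral sequence, we get $H_c^*(O_s\smallsetminus O_s')=0$. This proves the claim.

It follows that $H_c^*(Q)=H_c^*(O|_\Delta)$. To bound the latter we show that, for $r\leq R$,
\begin{equation}\label{E:support}
\dim\bigl(\calZ_{r,j}\cap(\Conf_r(X)\times\Delta)\bigr)\leq v-\max(j,h+2).
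\end{equation}
The bound $v-j$ is Lemma \ref{L:dimension}. For the other bound we distinguish two constructible parts. The part where $B(s)$ is finite maps to $\Delta$ with finite fibres, so \eqref{E:Delta} applies. If $B(s)$ is infinite, a chain with union $S$ can be prolonged by $h+2$ further bad sets. So $S$ is contained in a set $S'$ with $(S',s)\in\calZ_{r',h+2}$ and $r'\leq R+a(h+2)=m$. Each $S'$ has finitely many subsets, and Lemma \ref{L:dimension} gives \eqref{E:support}.

Now filter $O|_\Delta$ by the size $r$ of the support of $u$, and apply the Leray spectral sequence over $\Conf_r(X)\times\Delta$. By Lemma \ref{L:fibre} and \eqref{E:support}, its $j$-th row vanishes in total degrees greater than $j+2v-2\max(j,h+2)$. This number is at most $2v-h-2$.
\end{proof}

\section{Lefschetz duality and a cubical diagram}\label{S:cube}

The groups $H_c^*(O)$ are tied to the finite-dimensional space $V$. In this section we replace them by homology groups, which also make sense for local holomorphic sections.

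We fix an algebraic group $H$ of automorphisms of $E$ that preserves the sets $\Sigma_r$. It may be trivial. For a pair of $H$-spaces, $C^H$ denotes the chains on the Borel construction and $H^H_*$ denotes their homology. By the Serre spectral sequence, an equivariant map that is $c$-connected on $C$ is also $c$-connected on $C^H$.

Let $K\subset X$ be compact and semialgebraic. Let $W$ be either $V$, or the space $\calO(U,E\otimes L)$ for an open neighbourhood $U$ of $K$. As in Section \ref{S:resolution}, the set
\[
D(K,W)=\{(u,s)\in Y(K)\times W:s\text{ is not good on }u^{-1}(1)\}
\]
is closed in $\BR^e\times W$.

\begin{defin}\label{D:T}
Let $T(K,W)$ be the complex
\[
C^H\bigl((\BR^e\times W)\smallsetminus D(K,W),\ (\BR^e\smallsetminus Y(K))\times W\bigr)
\]
shifted down by $e$, and set
\[
T(K;L)=\colim_{U\supset K}T\bigl(K,\calO(U,E\otimes L)\bigr).
\]
\end{defin}

Both $T(K,V)$ and $T(K;L)$ are contravariant functors of $K$. Restriction of sections gives a natural map from the first to the second.

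\begin{lemma}\label{L:global}
If $L$ is $m$-spanning then $H^H_i(\Omega(L);\pi)\cong H_i(T(X,V)\otimes\pi)$ for all $i\leq h$ and all abelian groups $\pi$.
\end{lemma}
\begin{proof}
The pair $(\BR^e,\BR^e\smallsetminus Y(X))\times\Omega(L)$ is included equivariantly in the pair defining $T(X,V)$. Under \eqref{E:duality}, this inclusion induces in degree $e+i$ the map
\[
H_c^{2v-i}(Y(X)\times\Omega(L))\to H_c^{2v-i}(O).
\]
By Proposition \ref{P:resolution} the map is bijective for $i\leq h$ and surjective for $i=h+1$. So the inclusion is $(e+h+1)$-connected on $C$, and hence on $C^H$. Since $Y(X)$ is compact and contractible, \eqref{E:duality} shows that the homology of $(\BR^e,\BR^e\smallsetminus Y(X))$ is a single $\BZ$ in degree $e$. The K\"unneth theorem completes the proof.
\end{proof}

\begin{lemma}\label{L:local}
If $L$ is $R$-spanning then $T(K,V)\to T(K;L)$ is a quasi-isomorphism.
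\end{lemma}
\begin{proof}
We may assume that $H$ is trivial, and it suffices to compare $W=V$ with $W=\calO(U,E\otimes L)$ for a fixed $U$. Set $D_r=D(K,W)\cup(Y_r(K)\times W)$, so that $D_{-1}=D(K,W)$ and $D_R=Y(K)\times W$. The complements of the $D_r$ filter $T(K,W)$, naturally in $W$. By excision, the $r$-th quotient has, up to the shift, the homology of $(N_W,N_W\smallsetminus Z_W)$. Here
\[
Z_W=D_r\smallsetminus D_{r-1}=\{(u,s)\in Y_r^\circ(K)\times W:s\text{ is good on }u^{-1}(1)\},
\]
and $N_W$ is any open subset of $\BR^e\times W$ containing $Z_W$ as a closed subset.

The set $Y_r^\circ(K)$ is semialgebraic and locally closed, so there is a retraction $\rho\colon N\to Y_r^\circ(K)$ from an open neighbourhood $N\subset\BR^e$. We take
\[
N_W=\{(y,s)\in N\times W:s\text{ is good on }\rho(y)^{-1}(1)\}.
\]
Let $\mathcal E\to N$ be the vector bundle whose fibre at $y$ is the product of the spaces of $k$-jets of $E\otimes L$ at the $r$ points of the support of $\rho(y)$. The pair $(N_W,N_W\smallsetminus Z_W)$ is the preimage, under the evaluation map $N\times W\to\mathcal E$, of a pair of subsets of $\mathcal E$ that does not depend on $W$.

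Since $L$ is $R$-spanning, $N\times V\to\mathcal E$ has a continuous fibrewise linear section. By restriction this gives a section for the other choice of $W$ as well. The straight-line homotopy onto the section does not change the jets. So for both choices of $W$ the evaluation map is a homotopy equivalence onto the same pair in $\mathcal E$.
\end{proof}

\begin{lemma}\label{L:cover}
There are compact semialgebraic sets $K_1,\dots,K_l\subset X$, depending only on $X$ and $R$, such that
\begin{itemize}
\item[(i)] every set of at most $R$ points lies in some $K_j$;
\item[(ii)] every intersection $K_J=\bigcap_{j\in J}K_j$ is a finite disjoint union of compact sets, each convex in some holomorphic chart.
\end{itemize}
\end{lemma}
\begin{proof}
By a ball we mean the intersection of $X$ with a closed Euclidean ball centred on $X$. Cover $X$ by finitely many compact sets, each contained in a holomorphic chart. In any chart the function $y\mapsto|y-x|^2$ has positive definite Hessian at $y=x$. By compactness there is an $\varepsilon>0$ such that a ball of radius less than $\varepsilon$ meeting one of our compact sets lies in the corresponding chart and is convex there. Consequently every non-empty intersection of such balls is convex in some chart.

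For each point of $X^R$, choose disjoint balls of radius less than $\varepsilon$ centred at its distinct coordinates, and let $K$ be their union. The interiors of the sets $K^R$ cover $X^R$. A finite subcover gives the $K_j$.
\end{proof}

\begin{thm}\label{T:cube}
If $L$ is $m$-spanning then, for all $i\leq h$ and all abelian groups $\pi$,
\[
H_i^H(\Omega(L);\pi)\cong H_i\bigl(\Tot_JT(K_J;L)\otimes\pi\bigr).
\]
Moreover each $T(K_J;L)$ has finitely generated homology in every degree.
\end{thm}
\begin{proof}
By Lemma \ref{L:cover}(i) we have $Y(X)=\bigcup_jY(K_j)$, and clearly $Y(K_J)=\bigcap_{j\in J}Y(K_j)$. The same relations hold for the sets $D(-,V)$. Apply Lemma \ref{L:MV} to the Borel constructions of both members of the pair in Definition \ref{D:T}, and then apply Lemma \ref{L:local}. We obtain quasi-isomorphisms
\[
T(X,V)\to\Tot_JT(K_J,V)\to\Tot_JT(K_J;L)
\]
of complexes of torsion-free abelian groups. The first assertion now follows from Lemma \ref{L:global}. For the second, the pair defining $T(K_J,V)$ is semialgebraic, so its homology is finitely generated, and $BH$ has the homotopy type of a CW complex of finite type.
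\end{proof}

\section{Twisting by the powers of a torsor}\label{S:twist}

In this section all diagrams are indexed by the non-empty subsets $J$ of $\{1,\dots,l\}$. We use the same letter for a simplicial abelian group and its chain complex. Suppose given
\begin{itemize}
\item a diagram $G$ of connected simplicial abelian groups, written multiplicatively;
\item a $G$-torsor $P$, that is, a diagram of non-empty simplicial sets on which $G$ acts freely and transitively in each simplicial degree;
\item a diagram $F$ of simplicial $\BZ[G]$-modules that are torsion-free as abelian groups.
\end{itemize}
For $d\in\BZ$ we define the twisted diagram
\[
F\langle d\rangle=(P\times F)\big/\bigl((gp,x)\sim(p,g^dx)\bigr).
\]
It is a diagram of simplicial abelian groups. A vertex of $P_J$ determines an isomorphism $F_J\langle d\rangle\cong F_J$, but in general these isomorphisms cannot be chosen compatibly for all $J$.

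We use the convergence theorem of Quillen \cite[\S6]{Qu}. It states that if $I$ is a simplicial ideal in a simplicial commutative ring, quasi-regular in each degree and with $\pi_0I=0$, then $\pi_jI^\kappa=0$ for $j<\kappa$. An ideal $I\subset B$ is quasi-regular if $I/I^2$ is flat over $B/I$ and $\operatorname{Tor}^B_*(B/I,B/I)$ is the exterior algebra on $I/I^2$. The augmentation ideal of the group ring of a free abelian group has this property.

\begin{prop}\label{P:twist}
Suppose that each $F_J$ has finitely generated homology in every degree, and let $c$ be an integer. There is a bounded complex $M$ of finitely generated free $\Lambda$-modules such that
\[
H_i(M(d)\otimes\pi)\cong H_i\bigl(\Tot_JF_J\langle d\rangle\otimes\pi\bigr)
\]
for all $d\in\BZ$, all $i\leq c$ and all abelian groups $\pi$.
\end{prop}
\begin{proof}
We begin with two reductions. The disjoint union of the tensor powers of $P$ is a diagram $\widehat G$ of simplicial abelian groups, which is an extension of $\BZ$ by $G$. Choose a functorial cofibrant replacement $\widehat G'\to\widehat G$. This is an objectwise trivial fibration whose source is free abelian in each degree. Replace $G$ and $P$ by the preimages of $0$ and $1$ under $\widehat G'\to\BZ$. This does not change $F\langle d\rangle$, and $G$ remains connected. So we may assume that $G$ is free abelian in each degree.

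Next replace $F$ by $\BZ[EG]\otimes F$ with the diagonal action, where $EG$ is the usual functorial contractible free $G$-set. This changes each $F_J\langle d\rangle$ by a natural quasi-isomorphism. So we may also assume that $F$ is flat over $\BZ[G]$ in each degree.

Let $I\subset\BZ[G]$ be the augmentation ideal, take $\kappa=c+l+4$, and set $\overline F=F/I^\kappa F$. Since $G_J$ is connected, $\pi_0I_J=0$. By Quillen's theorem $I_J^\kappa$ has no homology below degree $\kappa$. By flatness, $I^\kappa F=I^\kappa\otimes_{\BZ[G]}F$ is computed by the bar construction with terms $I^\kappa\otimes\BZ[G]^{\otimes q}\otimes F$, so it too has no homology below degree $\kappa$. Thus $F_J\to\overline F_J$ is $\kappa$-connected. So is each of its twists, which is isomorphic to it. Consequently
\begin{equation}\label{E:truncate}
\Tot_JF_J\langle d\rangle\to\Tot_J\overline F_J\langle d\rangle\quad\text{is $(c+1)$-connected for every }d.
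\end{equation}

In each degree the ring $\BZ[G]/I^\kappa$ is a free abelian group, because the quotients $I^j/I^{j+1}$ are the symmetric powers of $G$. Hence $\overline F$ is torsion-free. For $g\in G$ set
\[
g^t=\sum_{j<\kappa}\binom tj(g-1)^j\ \in\ \Lambda\otimes\BZ[G]/I^\kappa .
\]
At $t=d$ this element specializes to $g^d$. The identity $(gg')^t=g^tg'^t$ holds at every integer, hence it holds identically. So $g\mapsto g^t$ defines an action of $G$ on $\Lambda\otimes\overline F$, compatible with the simplicial operators and with the maps of the diagram. Form
\[
\mathcal F=\bigl(P\times(\Lambda\otimes\overline F)\bigr)\big/\bigl((gp,x)\sim(p,g^tx)\bigr).
\]
This is a diagram of simplicial flat $\Lambda$-modules, and its base change along $t=d$ is $\overline F\langle d\rangle$.

Say that a complex of $\Lambda$-modules is \emph{finite through degree $c'$} if it receives a $c'$-connected map from a bounded complex of finitely generated free modules. This is the usual notion of pseudo-coherence in a range of degrees, and it is preserved by extensions. Now $\mathcal F_J\cong\Lambda\otimes\overline F_J$, and $\overline F_J$ has finitely generated homology below degree $\kappa$. So $\mathcal F_J$ is finite through degree $\kappa-1$. The complex $\Tot_J\mathcal F_J$ is an iterated extension of finitely many of these complexes, shifted down by at most $l-1$. There is therefore a $(c+1)$-connected map $M\to\Tot_J\mathcal F_J$ with $M$ as in the statement.

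The cone of this map is a bounded-below complex of flat modules, so its connectivity is preserved by base change. Thus $M(d)\to\Tot_J\overline F_J\langle d\rangle$ is $(c+1)$-connected for every $d$. Together with \eqref{E:truncate} this proves the proposition.
\end{proof}

\section{Polynomial models for spaces of good sections}\label{S:main}

We can now prove the main result. Recall that $X$ is a connected smooth complex projective variety and that $A$ is an ample line bundle. We are given a thin multi-jet condition on $E$, involving $k$-jets at no more than $a$ points, and an algebraic group $H$ of automorphisms of $E$ that preserves it. Set $\Omega_d=\Omega(A^d)$.

\begin{thm}\label{T:main}
For every $h\geq0$ there is a bounded complex $M$ of finitely generated free $\Lambda$-modules with the following property. Whenever $A^d$ is $a(2h+3)$-spanning,
\[
H_i^H(\Omega_d;\pi)\cong H_i(M(d)\otimes\pi)
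\]
for all $i\leq h$ and all abelian groups $\pi$. If $A$ is very ample and $E\otimes A^{d_0}$ is globally generated, this applies to all $d\geq d_0+a(k+1)(2h+3)-1$.
\end{thm}
\begin{proof}
Take the sets $K_J$ of Lemma \ref{L:cover}. With $U$ running over the open neighbourhoods of $K_J$, set
\[
G_J=\colim_U\Sing\calO(U)^\times,\qquad
P_J=\colim_U\Sing\{p\in\calO(U,A):p\text{ has no zero}\}.
\]
By Lemma \ref{L:cover}(ii) we may restrict to those $U$ that are finite disjoint unions of convex domains in charts. Such domains are Stein and contractible. So $A|_U$ is trivial, and every invertible holomorphic function on $U$ has a logarithm. Hence $G_J$ is connected and $P$ is a $G$-torsor.

Let $F_J$ be the simplicial abelian group of relative chains whose shift is $T(K_J;\calO_X)$. Multiplication by invertible functions preserves the bad sets of a section and commutes with $H$, so $G$ acts on $F$. The formula $(p,s)\mapsto s\otimes p^{\otimes d}$ identifies the diagram $F\langle d\rangle$, shifted down by $e$, with the diagram $J\mapsto T(K_J;A^d)$.

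Taking $d$ large, Theorem \ref{T:cube} shows that each $F_J\cong F_J\langle d\rangle$ has finitely generated homology in every degree. Apply Proposition \ref{P:twist} with $c=h+e$, shift the resulting complex down by $e$, and use Theorem \ref{T:cube} again. The last assertion is \eqref{E:spanning}.
\end{proof}

\begin{cor}\label{C:stability}
Let $i\geq0$.
\begin{itemize}
\item[(i)] There are an integer $b$ and functions $q_1,\dots,q_l$, each the product of a polynomial and a periodic function, such that for all large $d$
\[
H_i^H(\Omega_d;\BZ)\cong\BZ^b\oplus\BZ/q_1(d)\oplus\dots\oplus\BZ/q_l(d).
\]
In particular $\dim H_i^H(\Omega_d;\BQ)$ is eventually constant.
\item[(ii)] Let $p$ be a prime and $\nu\geq1$. There is a power $N$ of $p$ such that, among those $d$ for which $A^d$ is $a(2i+3)$-spanning, the group $H_i^H(\Omega_d;\BZ/p^\nu)$ depends only on $d$ modulo $N$.
\end{itemize}
\end{cor}
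\begin{proof}
Take $M$ as in Theorem \ref{T:main}, with $h=i$. Its differentials are matrices over $\Lambda$. Modulo $p^\nu$, each $\binom dj$ is a periodic function of $d$ whose period is a power of $p$. This gives (ii).

For (i), the rank of a polynomial matrix at $t=d$ equals its generic rank for all but finitely many $d$. So the rank of $H_i(M(d))$ is eventually constant. The torsion subgroup of $H_i(M(d))$ is that of the cokernel of $\partial\colon M(d)_{i+1}\to M(d)_i$. Its invariant factors are $\delta_j(d)/\delta_{j-1}(d)$, where $\delta_j(d)$ is the greatest common divisor of the $j\times j$ minors of $\partial$, and $j$ runs up to the rank.

Write these minors as $f_j\phi_1,\dots,f_j\phi_w$, where $f_j\in\BQ[t]$ has positive leading coefficient and $\phi_1,\dots,\phi_w\in\BZ[t]$ have no common factor over $\BQ$. The ideal that the $\phi$'s generate in $\BZ[t]$ contains a positive integer $N_j$. Hence $\gcd(\phi_1(d),\dots,\phi_w(d))$ divides $N_j$ and depends only on $d$ modulo $N_j$. So for large $d$, the number $\delta_j(d)$ is $f_j(d)$ times a positive periodic function. Finally $f_{j-1}$ divides $f_j$ in $\BQ[t]$, by Laplace expansion.
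\end{proof}

\section{Lefschetz pencils and generic coverings}\label{S:examples}

Take $E=\calO_X^{\oplus2}$ and $k=a=2$. Away from its zeros, a section $s=(s_0,s_1)$ defines a map $f=[s_0:s_1]$ to $\BP^1$. Let $\Sigma_1$ consist of the jets at which either $s=0$ and $ds$ has rank less than $2$, or $s\neq0$ and $f$ has a degenerate critical point. Let $\Sigma_2$ consist of the pairs of non-degenerate critical points of $f$ with the same critical value.

\begin{lemma}\label{L:Lefthin}
This multi-jet condition is thin.
\end{lemma}
\begin{proof}
Both sets are constructible and invariant under multiplication by invertible functions. The two parts of $\Sigma_1$ have codimensions $2+(n-1)$ and $n+1$. The set $\Sigma_2$ has codimension $2n+1$. Once its first jet is fixed, the second must be critical with a given value, which imposes $n+1$ conditions. This proves Definition \ref{D:thin}(ii).

For (i), let $s$ be good on a finite set $S$ and let $s'$ be close to $s$, with associated map $f'$. Near a zero of $s$ in $S$, the differential $ds'$ has rank $2$. So the zeros of $s'$ there are transverse and $f'$ has no critical point there. Near a regular point of $f$, the map $f'$ has no critical point either. Near a non-degenerate critical point of $f$, it has exactly one, which is non-degenerate and has a nearby value. The critical values of $f$ on $S$ are distinct, so $s'$ is good on a fixed neighbourhood of $S$.
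\end{proof}

\begin{cor}\label{C:Lef}
Theorem \ref{T:main} and Corollary \ref{C:stability} hold for the ordinary homology of the spaces $\Lef_d(X)$. When $A$ is very ample, the complex $M(d)$ computes this homology in degrees at most $h$ for all $d\geq12h+17$.
\end{cor}
\begin{proof}
A section is good on $X$ exactly when its two components form a basis of a Lefschetz pencil. So $\Omega_d\to\Lef_d(X)$ is a principal bundle for $H=\mathrm{GL}_2$, and $H_*^H(\Omega_d)=H_*(\Lef_d(X))$.
\end{proof}

Integral homology does not stabilize. To see this, take $X=\BP^2$ and $d\geq4$. The complement of $\Lef_d(\BP^2)$ in the Grassmannian has three divisorial components: the pencils containing a cuspidal curve, those containing a binodal curve, and those with a non-transverse base point. The classical formulas for the first two degrees, together with Pl\"ucker's formula for a plane section of the discriminant, give the degrees
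\[
12(d-1)(d-2),\qquad\tfrac32(d-1)(d-2)(3d^2-3d-11),\qquad3d(d-1).
\]
The group $H_1$ is the quotient of $\BZ^3$ by the vector of these degrees. Thus
\[
H_1(\Lef_d(\BP^2);\BZ)\cong\BZ^2\oplus\BZ/q(d),\qquad
q(d)=\begin{cases}\tfrac32(d-1)&\text{if $d$ is odd,}\\3(d-1)&\text{if }d\equiv0\bmod4,\\6(d-1)&\text{if }d\equiv2\bmod4.\end{cases}
\]
So both the polynomial factor and the periodic factor in Corollary \ref{C:stability}(i) occur.

A second example involves three points at a time. Let $X$ be a surface. A \emph{generic covering} is a map $X\to\BP^2$ whose only singularities are folds and cusps, and in which several critical points have the same image only when they are two folds with transverse branch curves. Take $E=\calO_X^{\oplus3}$ and $k=a=3$, and define the following sets.
\begin{itemize}
\item $\Sigma_1$ consists of the zeros of $s$ and the singular jets that are neither folds nor cusps. It has codimension $3$.
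\item $\Sigma_2$ consists of the pairs of folds or cusps with the same image, other than pairs of transverse folds. It has codimension $5$, and codimension at least $3$ once one jet is fixed.
\item $\Sigma_3$ consists of the triples of folds with the same image. It has codimension $7$, and codimension $6$ or $3$ once one or two jets are fixed.
\end{itemize}
In these counts a fold is one condition, a cusp is two, a coincidence of images is two, and a tangency is one. This verifies Definition \ref{D:thin}(ii). Property (i) is the classical stability of folds, cusps and transverse pairs of folds, which goes back to Whitney \cite{Wh}. Hence Theorem \ref{T:main} and Corollary \ref{C:stability} apply, with $H$ the group of scalars, to the space of generic coverings $f\colon X\to\BP^2$ with $f^*\calO(1)\cong A^d$.

We end with two limitations of the method. The range in Theorem \ref{T:main} and in Corollary \ref{C:stability}(ii) is linear. But the finitely many exceptional values of $d$ in Corollary \ref{C:stability}(i) are roots of minors of the differentials of $M$, and we give no bound for them. Also, we do not obtain a closed formula for the stable Betti numbers.

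\end{document}
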